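\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{babel}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}

\begin{document}

\title{Hyperbolic groups and uniformly convex metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every word hyperbolic group is shown to act properly and cocompactly by isometries on a proper, uniquely geodesic, uniformly convex metric space. The space satisfies the midpoint inequality of $CAT(-1)$-spaces with one constant weakened, and its modulus of convexity is quadratic. So Gromov's question on non-positively curved models of hyperbolic groups, recently answered in the negative for $CAT(0)$-spaces, has a positive answer for uniformly convex spaces.

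The same construction yields a proper, uniformly Lipschitz, affine action of every hyperbolic group on a Hilbert space. This proves a conjecture of Shalom.
\end{abstract}

\maketitle

Projections, circumcenters, reflexivity and asymptotic centers are basic tools on $CAT(0)$-spaces, and all of them need only uniform convexity of balls, see Kell \cite{Kell}. One would like to know whether this weaker axiom is satisfied by geometries which are out of reach of non-positive curvature. Word hyperbolic groups are the natural test. Gromov asked whether each of them acts geometrically, i.e.\ properly and cocompactly by isometries, on a $CAT(0)$- or even $CAT(-1)$-space, see \cite{Gromov,BH}. A counterexample was recently given in \cite{OAI}. In this paper we show that every hyperbolic group does act geometrically on a proper, uniquely geodesic space in which
\begin{equation}\label{eq:main}
\cosh d(z,m)\,\cosh\Big(\frac{c}{2}\,d(x,y)\Big)\le\frac12\cosh d(z,x)+\frac12\cosh d(z,y)
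\end{equation}
for all $x,y,z$. Here $m$ is the midpoint of $x$ and $y$, and $c>0$ depends on the group. For $c=1$ this is the $CAT(-1)$-condition, and for every $c>0$ it implies uniform convexity.

Several substitutes for a $CAT(0)$-model are known. The strongly bolic metrics of Mineyev and Yu \cite{MY} and the strongly hyperbolic metrics of Nica and \v{S}pakula \cite{NS} behave like $CAT(-1)$-metrics at large distances, but they are not geodesic. Lang's injective hull \cite{Lang} is a geodesic model and has a convex bicombing \cite{DL}, but in general its geodesics are not unique. The embeddings of Bonk and Schramm \cite{BS} into real hyperbolic spaces are not equivariant. Strictly convex Hilbert geometries of finite dimension give uniquely geodesic models for groups with Anosov representations \cite{DGK,Zimmer}, but hyperbolic groups need not be linear \cite{Kapovich}. To our knowledge even a model with strictly convex balls was not known in general.

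Shalom conjectured that every hyperbolic group has a proper affine action on a Hilbert space whose linear part is uniformly bounded, see \cite{Nowak}. Because of property (T) one cannot ask for an isometric action. Yu \cite{Yu} found proper isometric actions on $\ell^p$ for large $p$, Vergara \cite{Vergara} found proper uniformly Lipschitz actions on subspaces of $L^1$, and Lafforgue \cite{Lafforgue} found actions on Hilbert spaces without fixed points whose linear part grows polynomially. Nishikawa \cite{Nishikawa} proved the conjectured statement for $Sp(n,1)$ and its lattices. We obtain the full conjecture from the construction which leads to \eqref{eq:main}.

The first section relates \eqref{eq:main} to the convexities of \cite{Kell} and states the main theorem. In the second section random lengths are put on the edges of a Cayley graph. Averaging gives kernels which satisfy an estimate of Mineyev--Yu type and, in addition, have finite rank across every bottleneck. The estimate comes from coalescence of random geodesics, which was studied for hyperbolic groups by Basu and Mj \cite{BM}. The finite rank is what allows us to work with Hilbert spaces instead of $\ell^p$.

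In the third section the kernels are used to define Hilbert norms which depend on a base point, as do those in \cite{Lafforgue}. Then an invariant cone is constructed and \eqref{eq:main} is proved for its Hilbert metric. The model for this step is the embedding of a tree into infinite-dimensional hyperbolic space by Burger, Iozzi and Monod \cite{BIM}. Shalom's conjecture is deduced in the last section.

\section*{Hyperbolic convexity}

\begin{defn}[hyperbolic convexity]
A geodesic space $(X,d)$ is called hyperbolically convex with constant $c\in(0,1]$ if \eqref{eq:main} holds for all $x,y,z\in X$ and every midpoint $m$ of $x$ and $y$.
\end{defn}

\begin{rem*}
(1) In the hyperbolic plane \eqref{eq:main} is an equality with $c=1$. Hence the case $c=1$ is the midpoint form of $CAT(-1)$-comparison.

(2) A hyperbolically convex space is strictly $L$-convex in the sense of \cite[Appendix]{Kell} for $L(r)=(\cosh r-1)/(\cosh1-1)$. If it is also proper, every compactly supported probability measure $\nu$ has a barycenter, namely the unique minimizer of the strictly convex function $\int\cosh d(\cdot,z)\,d\nu(z)$.
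\end{rem*}

Following \cite{Kell}, a space is uniformly $\infty$-convex with modulus $\rho$ if for $r=\max\{d(x,z),d(y,z)\}$ the condition $d(x,y)>\epsilon r$ implies $d(m,z)\le(1-\rho(\epsilon))r$. This is what we mean by uniformly convex.

\begin{lem}\label{lem:uc}
Let $X$ be a geodesic space in which any two points $x,y$ have at least one midpoint $m$ satisfying \eqref{eq:main} for all $z$. Then $X$ is uniquely geodesic, hence hyperbolically convex, and
\begin{equation}\label{eq:max}
d(z,m)^2\le\max\{d(z,x)^2,d(z,y)^2\}-\frac{c^2}{4}d(x,y)^2 .
\end{equation}
In particular, $X$ is uniformly $\infty$-convex with modulus $c^2\epsilon^2/8$.
\end{lem}

\begin{proof}
Since $\cosh a\cosh b\ge\cosh\sqrt{a^2+b^2}$, inequality \eqref{eq:main} implies \eqref{eq:max}. If two points $z,z'$ had distinct midpoints $x$ and $y$, then \eqref{eq:max} would give $d(z,m)+d(m,z')<d(z,z')$. So midpoints, and therefore geodesics, are unique.
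\end{proof}

\begin{thm}\label{thm:main}
Every word hyperbolic group acts geometrically on a proper, hyperbolically convex metric space.
\end{thm}

By \cite{OAI} there is a hyperbolic group without a geometric action on a proper complete $CAT(0)$-space. So the constant $c$ cannot be omitted, and we get the following. This is the only place where \cite{OAI} is used.

\begin{cor}
There is a group which acts geometrically on a proper uniformly convex metric space but on no proper $CAT(0)$-space.
\end{cor}

\begin{rem*}
We do not claim that the space in Theorem \ref{thm:main} is finite-dimensional, Busemann, or $p$-convex for a finite $p$.
\end{rem*}

\section*{Random metrics}

\subsection*{Gromov products}

Fix a hyperbolic group $\Gamma$ and its Cayley graph for a finite generating set. We write $|xy|$ for the word distance, $B_r(z)\subset\Gamma$ for closed balls and $(x|y)_z=\frac12(|xz|+|yz|-|xy|)$. The last expression is $1$-Lipschitz in each variable. Fix an integer $\delta\ge1$ such that
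\[
(x|z)_o\ge\min\{(x|y)_o,(y|z)_o\}-\delta\qquad\text{for all }x,y,z,o\in\Gamma .
\]
The notation $a\lesssim b$ means $a\le Cb$, and $a\asymp b$ means $a\lesssim b\lesssim a$. Constants may depend on the Cayley graph and on numerical parameters fixed beforehand, but never on points or functions.

Along a geodesic $(z_0,\dots,z_n)$ in $\Gamma$ we use the coordinate
\[
t(x)=(x|z_n)_{z_0}\in[0,n],\qquad x\in\Gamma .
\]
It is $1$-Lipschitz and $t(z_j)=j$.

\begin{lem}\label{lem:coord}
\begin{enumerate}
\item For all $x$ and $j$,
\[
(x|z_n)_{z_j}\le(t(x)-j)_++\delta\quad\text{and}\quad(x|z_0)_{z_j}\le(j-t(x))_++\delta .
\]
\item If $|zw|=4\delta$, $(g|w)_z\le\delta$ and $(x|z)_w\le\delta$, then $(g|x)_z\le2\delta$.
\item If $t(g)\le j$ and $t(x)\ge j+4\delta$, then the assumptions of (2) hold for $z=z_j$ and $w=z_{j+4\delta}$.
\end{enumerate}
\end{lem}

\begin{proof}
Hyperbolicity gives $(x|z_j)_{z_0}\ge\min\{t(x),j\}-\delta$. Subtracting $(x|z_j)_{z_0}$ from $t(x)$ and from $j$ gives the two products in (1). In (2) we have $(x|w)_z\ge3\delta$ and $\delta\ge\min\{(g|x)_z,(x|w)_z\}-\delta$. Finally (3) follows from (1), since $(g|w)_z\le(g|z_n)_z$ and $(x|z)_w\le(x|z_0)_w$.
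\end{proof}

\subsection*{Two kernels}

Give each edge of the Cayley graph length $1$ or $2$, independently and with equal probability. Let $T$ be the resulting path metric on $\Gamma$, so that $|xy|\le T(x,y)\le2|xy|$. Changing the lengths of $M$ edges changes every value of $T$ by at most $M$.

The $T$-geodesics are quasi-geodesics with uniform constants. By the Morse lemma \cite[III.H.1.7]{BH} they lie at uniformly bounded Hausdorff distance from word geodesics with the same endpoints. Hence there is an integer $D$ such that for every choice of lengths
\begin{itemize}
\item each $T$-geodesic from $a$ to $b$ lies in $I(a,b)=\{v\,|\,(a|b)_v\le D\}$;
\item if $(a|b)_z\le r$, then each $T$-geodesic from $a$ to $b$ meets $B_{r+D}(z)$.
\end{itemize}
The first property shows that $T(a,b)$ depends only on the edges with both ends in $I(a,b)$. The second one applies in particular to word geodesics.

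For $s\in(0,1]$ put
\[
k(x,y)=\E\,e^{sT(x,y)}\qquad\text{and}\qquad\bar T(x,y)=\E\,T(x,y),
\]
and write $k_x=k(x,\cdot)$ and $\bar T_x=\bar T(x,\cdot)$. Both kernels are symmetric and $\Gamma$-invariant. Moreover
\[
e^{s|xy|}\le k(x,y)\le e^{2s|xy|}\qquad\text{and}\qquad k_x\le e^{2s|xy|}k_y .
\]

\begin{lem}[finite rank]\label{lem:rank}
Fix $r\ge0$. Let $z\in\Gamma$ and $U,U'\subset\Gamma$ satisfy $(g|x)_z\le r$ for all $g\in U$ and $x\in U'$. Then the restrictions to $U'$ of the functions $k_g$ and $\bar T_g$, $g\in U$, span a finite-dimensional space. Furthermore,
\begin{equation}\label{eq:mult}
k(g,x)\asymp k(g,z)\,k(z,x)\qquad\text{whenever }(g|x)_z\le r .
\end{equation}
\end{lem}

\begin{proof}
Let $B=B_{r+D}(z)$ and $P_x(b)=T(x,b)-T(x,z)$ for $b\in B$. The random vector $P_x$ has integer entries of modulus at most $2(r+D)$, so it ranges over a fixed finite set. If $(g|x)_z\le r$, every $T$-geodesic from $g$ to $x$ meets $B$, and therefore
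\begin{equation}\label{eq:split}
T(g,x)=T(g,z)+T(z,x)+\min_B(P_g+P_x).
\end{equation}
A point $v\in I(g,b)$ with $b\in B$ satisfies $(g|v)_z=|vz|-(g|z)_v\ge|vz|-r-2D$. The same holds with $x$ in place of $g$. By hyperbolicity $I(g,b)\cap I(x,b')\subset B_{2r+2D+\delta}(z)$ for all $b,b'\in B$. Let $\xi$ record the lengths of the edges in this ball. Given $\xi$, the pairs $(T(g,z),P_g)$ and $(T(x,z),P_x)$ are independent. Thus
\[
k(g,x)=\sum_{\xi,p,p'}\mathbb P(\xi)\,e^{s\min(p+p')}\,\E\big(e^{sT(g,z)}1_{\{P_g=p\}}\,\big|\,\xi\big)\,\E\big(e^{sT(x,z)}1_{\{P_x=p'\}}\,\big|\,\xi\big).
\]
This is a finite sum of products of a function of $g$ and a function of $x$. Taking the expectation of \eqref{eq:split} gives such a formula for $\bar T$ as well.

As $\xi$ involves a bounded number of edges, $\E(e^{sT(g,z)}\,|\,\xi)\asymp k(g,z)$, and likewise for $x$. Since $\min(p+p')$ is bounded, \eqref{eq:mult} follows.
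\end{proof}

\begin{lem}[loss of memory]\label{lem:gap}
There are $\mu\in(0,1]$ and $n_0$, independent of $s\in(0,1]$, with the following property. Suppose that along some geodesic $t(g),t(g')\le i$ and $t(x),t(x')\ge j$, where $i,j$ are integers with $j-i\ge n_0$. Then
\[
\Big|\frac{k(g,x)\,k(g',x')}{k(g,x')\,k(g',x)}-1\Big|\lesssim e^{-\mu(j-i)}
\]
and
\[
|\bar T(g,x)+\bar T(g',x')-\bar T(g,x')-\bar T(g',x)|\lesssim e^{-\mu(j-i)} .
\]
\end{lem}

\begin{proof}
Put $D_1=D+2\delta$, $N=7D_1$ and $n_0=2N+4\delta$. An integer $m\in[i+N,j-N-4\delta]$ is called a pivot if, among the edges of the block $B_{3N}(z_m)$, exactly those of the segment $(z_{m-N},\dots,z_{m+N})$ have length $1$.

Step 1: If $m$ is a pivot, then
\begin{equation}\label{eq:pivot}
T(g,x)=T(g,z_m)+T(z_m,x),
\end{equation}
and the same holds when $g'$ or $x'$ is substituted. Indeed, by Lemma \ref{lem:coord} a $T$-geodesic from $g$ to $x$ has vertices $a\in B_{D_1}(z_{m-N})$ and $b\in B_{D_1}(z_{m+N})$. Its part between $a$ and $b$ has $T$-length at most $2N+4D_1$, so it stays in the block. This part has at least $2N-2D_1$ edges, so at most $6D_1$ of them have length $2$. It therefore meets the segment within $6D_1$ steps of $a$ and within $6D_1$ steps of $b$. These two meeting points are $z_{m'}$ and $z_{m''}$ with $m'\le m\le m''$. Between them the segment is itself a $T$-geodesic, which gives \eqref{eq:pivot}.

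Step 2: Choose a maximal progression $m_1<\dots<m_l$ with difference $10N$ in the admissible interval. Then $l\ge1$, $l\gtrsim j-i$, and the blocks are disjoint. By \eqref{eq:split} at $z_i$ the random variable $T(g,x)+T(g',x')-T(g,x')-T(g',x)$ is bounded by a constant. By \eqref{eq:pivot} it vanishes as soon as some $m_a$ is a pivot. These are independent events whose probability is bounded below, so the estimate for $\bar T$ follows.

Step 3: Take a second, independent sample of edge lengths with metric $T'$, and put
\[
W=e^{sT(g,x)+sT'(g',x')},\qquad W'=e^{sT(g,x')+sT'(g',x)} .
\]
We have to estimate $\E W/\E W'$. Let $\Omega_a$ be the event that $m_a$ is the first of $m_1,\dots,m_l$ which is a pivot for both samples. Put $z=z_{m_a}$ and exchange the two samples on the edges with both ends in $J=I(z,x)\cup I(z,x')$. This is a measure preserving involution.

As in the proof of Lemma \ref{lem:rank}, the set $J$ meets $I(g,z)\cup I(g',z)$ only inside $B_{D+3\delta}(z)$. On $\Omega_a$ the two samples agree there. Moreover $J$ misses the earlier blocks, because a point $v$ of such a block has $(z|x)_v\ge10N-\delta-3N>D$, and likewise for $x'$. So the involution preserves $\Omega_a$, and on $\Omega_a$ it preserves $T(g,z)$ and $T'(g',z)$. It turns $T(z,x)+T'(z,x')$ into $T'(z,x)+T(z,x')$. By \eqref{eq:pivot} we get $\E(W1_{\Omega_a})=\E(W'1_{\Omega_a})$. Let $Z$ be the sum of these numbers over $a$.

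Finally let $M$ be the number of edges of a block, and consider the probability measure with density $W/\E W$. Given all lengths outside one block, the probability that this block is a pivot for both samples is at least $p=4^{-M}e^{-2M}$. Hence $1-(1-p)^l\le Z/\E W\le1$. The same holds for $W'$, and the estimate for $k$ follows.
\end{proof}

From now on $s=\mu/4$ and $\theta=e^{-s}$.

\section*{Hilbert spaces of functions}

Two cases are treated together. The first leads to Theorem \ref{thm:main} and the second to Shalom's conjecture.
\begin{itemize}
\item[(A)] $\kappa=k$, and the only elementary function at a point $g$ is $k_g$.
\item[(B)] $\kappa\equiv1$, and the elementary functions at $g$ are the constant $1$ and the differences $\bar T_{g'}-\bar T_g$ with $|gg'|=1$.
\end{itemize}
In both cases $\kappa_g=\kappa(g,\cdot)$ is elementary at $g$. For $U\subset\Gamma$ let $\F(U)$ be the real linear span of the elementary functions at points of $U$. On $\F(\Gamma)$ we have the norms
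\[
|f|_y=\sup_{x\in\Gamma}\frac{|f(x)|}{\kappa(y,x)} .
\]
They are comparable for base points at bounded distance. For fixed $R$, finite dimension and $\Gamma$-invariance show that every $f\in\F(B_R(y))$ is a combination of elementary functions at points of $B_R(y)$ with coefficients of modulus $\lesssim|f|_y$.

\begin{lem}\label{lem:proj}
There is $R_0$ with the following property. For every geodesic $(z_0,\dots,z_n)$, every $0\le j\le n$ and every $f\in\F(\{t\le j\})$ there is $f^{(j)}\in\F(B_{R_0}(z_j))$ such that $f^{(j)}=f$ on $\{t\ge j+4\delta\}$ and
\[
|f^{(j)}|_{z_j}\lesssim\sup_{t(x)\ge j}\frac{|f(x)|}{\kappa(z_j,x)} .
\]
One can take $f^{(n)}=0$.
\end{lem}

\begin{rem*}
By Lemma \ref{lem:coord}(1) the set $\{t\ge j+4\delta\}$ contains all $x$ with $(x|z_n)_{z_j}\ge5\delta$.
\end{rem*}

\begin{proof}
If $j+4\delta>n$, take $f^{(j)}=0$. Otherwise let $z=z_j$, $w=z_{j+4\delta}$ and
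\[
U=\{g\,|\,(g|w)_z\le\delta\},\qquad U'=\{x\,|\,(x|z)_w\le\delta\}.
\]
By Lemma \ref{lem:coord} we have $\{t\le j\}\subset U$ and $\{t\ge j+4\delta\}\subset U'$. Also $U'\subset\{t\ge j\}$, since $(x|z_n)_z\ge3\delta$ on $U'$. Lemma \ref{lem:coord}(2) and Lemma \ref{lem:rank} with $r=2\delta+1$ show that the restrictions of $\F(U)$ to $U'$ form a finite-dimensional space. So restriction has a linear section with values in $\F(B_{R_0}(z))$ for some $R_0$. The section is bounded from the norm $\sup_{U'}|f|/\kappa_z$ to $|\cdot|_z$. These data depend only on $(z,w)$, and there are finitely many such pairs up to translation.
\end{proof}

Put $E_y=\F(B_{R_0+4\delta}(y))$ and choose a $\Gamma$-invariant family of Euclidean norms on these finite-dimensional spaces. They are uniformly equivalent to $|\cdot|_y$. For $o\in\Gamma$ let
\[
E_y(o)=\{f\in E_y\,|\,f(x)=0\text{ whenever }(x|o)_y\ge9\delta\}.
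\]
These are the functions which, seen from $y$, vanish in the direction of $o$. For given $x$ only finitely many $y$ satisfy $(x|o)_y<9\delta$. So $(f_y)\mapsto\sum_yf_y$ maps the Hilbert sum $\bigoplus_yE_y(o)$ to functions on $\Gamma$, and its kernel is closed.

\begin{defn}[the spaces $V_o$]
The Hilbert space $V_o$ is the image of this map with the quotient norm $\|\cdot\|_o$.
\end{defn}

Left translation by $g\in\Gamma$ is an isometry $V_o\to V_{go}$. The next lemma says that larger parameters in the definition would give an equivalent norm.

\begin{lem}\label{lem:param}
Fix $R,L\in\mathbb N$. For each $y$ let $f_y\in\F(B_R(y))$ vanish at all $x$ with $(x|o)_y\ge L$. If $\sum|f_y|_y^2<\infty$, then $\sum f_y\in V_o$ and
\[
\Big\|\sum_yf_y\Big\|_o^2\lesssim\sum_y|f_y|_y^2 .
\]
In particular, $\F(\Gamma)\subset V_o$.
\end{lem}

\begin{proof}
It suffices to write a single $f=f_y$ as a sum of boundedly many elements of spaces $E_v(o)$, with $|vy|\lesssim1$ and with norms $\lesssim|f|_y$.

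Write $f=\sum a_\varphi\varphi$ with $|a_\varphi|\lesssim|f|_y$, where $\varphi$ is elementary at a point $g=g(\varphi)\in B_R(y)$. Put $M=\max\{R,L\}$ and $r=(|yo|-M)_+$. Choose geodesics from $y$ and from $g$ to $o$. Let $w$ and $w_g$ be their points at distance $r$ from $o$. Since $(y|g)_o\ge r$, we have $(w|w_g)_o\ge r-2\delta$, that is $|ww_g|\le4\delta$.

Apply Lemma \ref{lem:proj} to $\varphi$ along the geodesic $(z_j)$ from $g$ to $o$. If $w_g=z_l$, then $l=l(\varphi)\le M+R$, and with $\varphi^{(-1)}=\varphi$
\[
\varphi=\sum_{j=0}^{l}\big(\varphi^{(j-1)}-\varphi^{(j)}\big)+\varphi^{(l)} .
\]
All terms have bounded norm, and $\varphi^{(j-1)}-\varphi^{(j)}\in E_{z_j}(o)$. The remainder $h=\sum a_\varphi\varphi^{(l(\varphi))}$ lies in $E_w$. Suppose that $(x|o)_w\ge9\delta$. Then $(x|o)_{w_g}\ge5\delta$ for every $g$, so $h(x)=f(x)$. Moreover $w\ne o$, so $|yw|=M$, and Lemma \ref{lem:coord}(1) gives $(x|o)_y\ge M\ge L$. Hence $h(x)=0$ and $h\in E_w(o)$.

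For the last claim take $y=o$ and $L=1$. Then the vanishing condition is empty.
\end{proof}

\begin{lem}[transport]\label{lem:transport}
Fix $R\in\mathbb N$. Let $(z_0,\dots,z_n)$ be a geodesic from $o$ to $o'$, let $f_i\in\F(B_R(z_i))$ and put $F=\sum_{i=0}^nf_i$. Then
\[
\Big\|F-\frac{F(o')}{\kappa(o,o')}\kappa_o\Big\|_{o'}^2\lesssim\sum_{i=0}^n|f_i|_{z_i}^2 .
\]
\end{lem}

\begin{proof}
Move $f_i$ to the index $\min\{i+R,n\}$ and double $R$. After this we may assume $f_i\in\F(\{t\le i\})$. Put $b_i=|f_i|_{z_i}$ and $c_i=f_i(o')/\kappa(o,o')$. In case (B) we subtract the constant $c_i$ from $f_i$, so that $c_i=0$. We claim that for $t(x)\ge j$
\begin{equation}\label{eq:decay}
\begin{aligned}
|c_i|\,\kappa(o,x)&\lesssim\theta^{i-j}\,b_i\,\kappa(z_j,x)&&\text{if }i>j,\\
|f_i(x)-c_i\kappa(o,x)|&\lesssim\theta^{j-i}\,b_i\,\kappa(z_j,x)&&\text{if }i\le j.
\end{aligned}
\end{equation}
In case (A), formula \eqref{eq:mult} gives $|c_i|\lesssim b_i/k(o,z_i)$ and $k(o,x)\asymp k(o,z_j)k(z_j,x)$. This proves the first line, and also the second one for bounded $j-i$. For large $j-i$ expand $f_i$ into elementary functions and apply Lemma \ref{lem:gap} with $g'=o$ and $x'=o'$. We get
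\[
|f_i(x)-c_ik(o,x)|\lesssim b_i\frac{k(o,x)}{k(o,z_i)}e^{-\mu(j-i)}\lesssim b_i\,k(z_j,x)\,e^{(2s-\mu)(j-i)},
\]
which suffices. In case (B) the first line is void. The second one is trivial for bounded $j-i$, and otherwise it follows from the estimate for $\bar T$ in Lemma \ref{lem:gap} with $x'=o'$.

For $-1\le j\le n$ let
\[
H_j=\sum_{i\le j}(f_i-c_i\kappa_o)-\sum_{i>j}c_i\kappa_o ,
\]
so that $H_j-H_{j-1}=f_j$. Put $G_{-1}=H_{-1}$, $z_{-1}=o$, and $G_j=H_j^{(j)}$ for $j\ge0$. By Lemma \ref{lem:proj} and the estimates above, $|G_j|_{z_j}\lesssim\sum_i\theta^{|i-j|}b_i$. The function $p_j=G_{j-1}+f_j-G_j$ lies in $\F(B_{R+R_0+1}(z_j))$ and vanishes at all $x$ with $(x|o')_{z_j}\ge5\delta$. Since $G_n=0$,
\[
\sum_{j=0}^np_j=H_{-1}+F=F-\frac{F(o')}{\kappa(o,o')}\kappa_o .
\]
Convolution with $\theta^{|i|}$ is bounded on $\ell^2$, so $\sum|p_j|_{z_j}^2\lesssim\sum b_i^2$. Now apply Lemma \ref{lem:param}.
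\end{proof}

The following estimate is the key to both theorems. Its constant does not depend on the distance between the base points.

\begin{prop}[change of base point]\label{prop:base}
The set $V=V_o$ does not depend on $o$, and for all $o,o'\in\Gamma$ and $F\in V$
\begin{equation}\label{eq:base}
\Big\|F-\frac{F(o')}{\kappa(o,o')}\kappa_o\Big\|_{o'}\lesssim\|F\|_o .
\end{equation}
In case (A) we also have
\begin{equation}\label{eq:A}
|F(x)|\lesssim k(o,x)\|F\|_o,\qquad\|k_o\|_x\asymp k(o,x),\qquad\|F\|_x\lesssim k(o,x)\|F\|_o ,
\end{equation}
and in case (B)
\begin{equation}\label{eq:B}
|F(x)|\lesssim(1+|ox|)^{1/2}\,\|F\|_o .
\end{equation}
\end{prop}

\begin{proof}
Let $F=\sum f_y$ with $f_y\in E_y(o)$ and $\sum|f_y|_y^2\lesssim\|F\|_o^2$. Suppose first that $(o|o')_y\ge10\delta$. By hyperbolicity $f_y$ vanishes at all $x$ with $(x|o')_y\ge10\delta$, and in particular at $o'$. By Lemma \ref{lem:param} the sum of all these $f_y$ has $o'$-norm $\lesssim\|F\|_o$. Every other $y$ is within $10\delta+D$ of a fixed geodesic from $o$ to $o'$. Assign it to a nearest vertex of this geodesic. Each vertex receives boundedly many $y$, so Lemma \ref{lem:transport} applies to the remaining sum. This proves \eqref{eq:base}. As $\kappa_o\in V_{o'}$, it also shows $V_o\subset V_{o'}$.

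Only points $y$ within $9\delta+D$ of a geodesic $(z_j)$ from $o$ to $x$ contribute to $F(x)$. By the Cauchy--Schwarz inequality
\[
F(x)^2\lesssim\|F\|_o^2\sum_j\kappa(z_j,x)^2 .
\]
This is \eqref{eq:B}. In case (A) we have $k(z_j,x)\lesssim\theta^jk(o,x)$, which gives the first part of \eqref{eq:A}. In particular $k(o,x)\lesssim\|k_o\|_x$. For the reverse inequality write $k_o=\sum_{j=0}^n(k_o^{(j-1)}-k_o^{(j)})$ along the same geodesic, with $k_o^{(-1)}=k_o$. The $j$-th term has $|\cdot|_{z_j}$-norm $\lesssim k(o,z_j)\lesssim\theta^{n-j}k(o,x)$, and Lemma \ref{lem:param} applies. The last part of \eqref{eq:A} follows from the first two and \eqref{eq:base}.
\end{proof}

\section*{Convex cones and the Hilbert metric}

In this section we are in case (A).

\subsection*{An invariant cone}

For $o\in\Gamma$ let $\Lambda_o$ be the set of functionals
\[
\ell(F)=\frac{F(x)}{k(o,x)}+\frac{F(x')}{k(o,x')},\qquad\text{where }(x|x')_o=0 .
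\]
By \eqref{eq:A} we have $|\ell(F)|\lesssim\|F\|_o$. For every $g$ one of $(g|x)_o$ and $(g|x')_o$ is at most $\delta$, so $\ell(k_g)\gtrsim k(o,g)$ by \eqref{eq:mult}. Hence we can fix $A$ such that $A\ell(k_g)\ge2\|k_g\|_o$ for all $g$, $o$ and $\ell\in\Lambda_o$. The functions
\[
q_{o,\ell}(F)=A\ell(F)-\|F\|_o
\]
are concave, positively homogeneous, and uniformly Lipschitz with respect to $\|\cdot\|_o$.

\begin{defn}[the cones]
Let $\C$ be the set of all $F\in V$ with $q_{o,\ell}(F)\ge0$ for all $o$ and all $\ell\in\Lambda_o$. Let $\K$ be the closed convex cone generated by the functions $k_g$. We write $F\preceq G$ if $G-F\in\C$.
\end{defn}

Both cones are closed, convex and $\Gamma$-invariant. By the choice of $A$
\begin{equation}\label{eq:slack}
q_{o,\ell}(F)\ge\|F\|_o\qquad\text{for }F\in\K ,
\end{equation}
so $\K\subset\C$. Taking $x=x'=o$ we see that
\begin{equation}\label{eq:value}
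\|F\|_o\asymp F(o)\qquad\text{for }F\in\C .
\end{equation}
In particular, non-zero elements of $\C$ are strictly positive functions. Next, $q_{x,\ell}(k_o)\gtrsim k(o,x)$ by \eqref{eq:slack}, while $\|G\|_x\lesssim k(o,x)\|G\|_o$. So there is $C_0$ such that
\begin{equation}\label{eq:unit}
\pm G\preceq C_0\|G\|_o\,k_o\qquad\text{for all }G\in V\text{ and }o\in\Gamma .
\end{equation}

\begin{lem}\label{lem:valley}
For $F\in\C$ and $a,b\in\Gamma$ there is $z\in\Gamma$ with $F(z)^2\lesssim F(a)F(b)/k(a,b)$.
\end{lem}

\begin{proof}
Assume $F\ne0$. For $z$ on a geodesic from $a$ to $b$ the definition of $\C$ gives
\[
F(z)\lesssim\frac{F(a)}{k(a,z)}+\frac{F(b)}{k(z,b)} .
\]
The product of the two summands is $\asymp F(a)F(b)/k(a,b)$. Their quotient changes by a bounded factor when $z$ moves one step. By \eqref{eq:A} and \eqref{eq:value} it is $\gtrsim1$ at $z=a$ and $\lesssim1$ at $z=b$. So the summands are comparable for some $z$.
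\end{proof}

\begin{prop}[uniform convexity of the cone]\label{prop:cone}
There is $c_0>0$ such that for all $a\in\Gamma$ and all $u,v\in\C$ with $u(a)=v(a)=1$
\[
u+v\succeq c_0\|u-v\|_a^2\,k_a .
\]
\end{prop}

\begin{proof}
Fix $b\in\Gamma$ and $\ell\in\Lambda_b$. Put $q=q_{b,\ell}$, $w=u+v$, $S=w(b)$, $K=k(a,b)$ and $\epsilon=\|u-v\|_a$. Since $\|k_a\|_b\lesssim K$, it suffices to prove $q(w)\gtrsim K\epsilon^2$.

Apply Lemma \ref{lem:valley} to $w$. By \eqref{eq:value} we get a point $z$ at which $u$, $v$ and $w$ all have norm $\lesssim\sqrt{S/K}$. As $u-v$ vanishes at $a$, inequality \eqref{eq:base} gives $\epsilon\lesssim\|u-v\|_z$. Hence $K\epsilon^2\lesssim S$. Again by \eqref{eq:base},
\[
\Big\|w-\frac{S}{k(z,b)}k_z\Big\|_b\lesssim\sqrt{S/K}.
\]
Together with \eqref{eq:slack} this gives $q(w)\ge c_1S-C_1\sqrt{S/K}$ for some constants $c_1,C_1>0$. If $SK\ge(2C_1/c_1)^2$, then $q(w)\ge c_1S/2$ and we are done.

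So assume $S\lesssim1/K$. Then $\|u\|_b,\|v\|_b\lesssim1/K$ by \eqref{eq:value}. The reverse inequalities follow from \eqref{eq:A} and $u(a)=v(a)=1$. Put $\alpha=\|u\|_b/\|v\|_b\asymp1$ and $h=u-\alpha v$. Since $q(u),q(v)\ge0$ and $\|\cdot\|_b$ is a Hilbert norm,
\[
q(w)\ge\|u\|_b+\|v\|_b-\|w\|_b=\frac{\|h\|_b^2}{\alpha\,(\|u\|_b+\|v\|_b+\|w\|_b)}\gtrsim K\|h\|_b^2 .
\]
It remains to show $\epsilon\lesssim\|h\|_b$. The operator $QF=F-F(a)k_b/K$ satisfies $\|QF\|_a\lesssim\|F\|_b$ by \eqref{eq:base}. We have $u-v=Q(u-v)=Qh-(1-\alpha)Qv$ and $|1-\alpha|=|h(a)|\lesssim K\|h\|_b$. Therefore
\[
\epsilon\lesssim\|h\|_b+K\|h\|_b\|v\|_b\lesssim\|h\|_b .\qedhere
\]
\end{proof}

\subsection*{The space and the action}

Let $\K_0=\{F\in\K\,|\,\inf F>0\}$. This is a $\Gamma$-invariant convex cone which contains all $k_g$.

\begin{lem}\label{lem:center}
There is $C_2$ such that every $F\in\K_0$ satisfies
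\[
C_2^{-1}F(o)k_o\preceq F\preceq C_2F(o)k_o\qquad\text{for some }o\in\Gamma .
\]
\end{lem}

\begin{proof}
Choose $o$ with $F(o)\le2\inf F$. Lemma \ref{lem:valley} gives $F(x)\gtrsim F(o)k(o,x)$ for all $x$. By \eqref{eq:slack} and \eqref{eq:A} we get $q_{x,\ell}(F)\gtrsim F(o)\|k_o\|_x$, which is the lower bound. The upper bound follows from \eqref{eq:value} and \eqref{eq:unit}.
\end{proof}

In view of \eqref{eq:unit}, the set $\K_0$ lies in the interior of $\C$. Let $X$ be the set of rays in $\K_0$. It carries Hilbert's projective metric \cite{Birkhoff}
\[
d_H(F,G)=\log\big(M(F/G)\,M(G/F)\big),\qquad M(F/G)=\min\{\tau>0\,|\,F\preceq\tau G\},
\]
and $\Gamma$ acts on it by isometries. The plane spanned by two distinct rays of $\K_0$ meets $\C$ in a closed pointed cone, which is the positive quadrant in suitable coordinates. In these coordinates $d_H(F,G)=|\log(F_1/F_2)-\log(G_1/G_2)|$. So straight segments are geodesics of $X$.

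\begin{lem}\label{lem:geometric}
The space $(X,d_H)$ is proper and the action of $\Gamma$ is geometric.
\end{lem}

\begin{proof}
Fix $o$. If $z$ lies on a geodesic from $o$ to $g$, then \eqref{eq:base}, \eqref{eq:A} and \eqref{eq:mult} give
\[
\Big\|\frac{k_g}{k(o,g)}-\frac{k_z}{k(o,z)}\Big\|_o\lesssim\frac{\|k_g\|_z}{k(o,g)}\lesssim\theta^{|oz|} .
\]
So the functions $k_g/k(o,g)$ form a totally bounded subset of $V$. Its closed convex hull $\{F\in\K\,|\,F(o)=1\}$ is therefore compact.

Let $F_n\in\K_0$ satisfy $F_n(o)=1$ and $d_H(F_n,k_o)\le r$. Then $F_n\succeq e^{-r}k_o$. A subsequence converges in norm to some $F\in\K$ with $F\succeq e^{-r}k_o$. Hence $F\in\K_0$, and by \eqref{eq:unit} the subsequence converges with respect to $d_H$. Thus $X$ is proper.

The action is cocompact by Lemma \ref{lem:center}. Evaluation at $h$ gives $M(k_g/k_h)\ge k(g,h)$. So $d_H(k_g,k_h)\ge2s|gh|$ and the action is proper.
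\end{proof}

\subsection*{Convexity of the distance}

From now on $x,y,z$ denote points of $X$, and also representatives of them in $\K_0$.

\begin{lem}\label{lem:local}
There are $\eta,c_2\in(0,1]$ with the following property. Let $x,y,z\in X$ with $0<\epsilon=d_H(x,y)\le1$, and let $m$ be the midpoint of the straight segment from $x$ to $y$. Denote by $r$, $\bar r$ and $\Delta$ the maximum, the mean and the absolute difference of $d_H(x,z)$ and $d_H(y,z)$. Then
\begin{enumerate}
\item $d_H(m,z)\le\bar r+\epsilon\Delta/4$;
\item $d_H(m,z)\le\bar r-c_2\epsilon^2/(1-e^{-r})$ if $\Delta\le\eta\epsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose representatives with $M(z/x)=M(z/y)=1$. Then $M(x/y)$ and $M(y/x)$ are at least $1$. So in the coordinates of the quadrant we may assume $x=(1,1)$ and $y=(y_1,y_2)$ with $y_2\le1\le y_1=e^\epsilon y_2$. The midpoint is the ray through $\sqrt{y_1y_2}\,x+y$. Hence it is represented by
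\[
m=ax+(1-a)y\qquad\text{with}\quad|2a-1|\le\epsilon/4 .
\]
We have $z\preceq m$ and, because $\Delta\le\epsilon$,
\begin{equation}\label{eq:upper}
\log M(m/z)\le\bar r+\log\Big(\cosh\frac\Delta2+\frac\epsilon4\sinh\frac\Delta2\Big)\le\bar r+\frac{\epsilon\Delta}4 .
\end{equation}
This proves (1).

For (2) take $o$ from Lemma \ref{lem:center} for $x$, and rescale all representatives by one factor so that $x(o)=1$. Then $x$, $y$ and $k_o$ dominate each other in the order $\preceq$ up to constants. Put $\tau=e^r$, $\beta=1-\tau^{-1}$, $u=(x-z)/\beta$ and $v=(y-z)/\beta$. Then
\[
\tau z-x=(\tau-1)(x-u),\qquad\tau z-y=(\tau-1)(y-v),
\]
so $0\preceq u\preceq x$ and $0\preceq v\preceq y$. The facts used below are symmetric in $x$ and $y$, so we may assume $v(o)\le u(o)$. As $x\ne y$ we have $u(o)>0$. Let $\alpha=v(o)/u(o)\in[0,1]$ and $h=v-\alpha u$. Then $x-y=\beta((1-\alpha)u-h)$, and \eqref{eq:unit} and \eqref{eq:value} give
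\begin{equation}\label{eq:eps}
\epsilon\lesssim\|x-y\|_o\lesssim\beta\,\big(1-\alpha+\|h\|_o\big).
\end{equation}
By \eqref{eq:unit} there is a constant $\eta_0>0$ such that $\|G\|_o\le\eta_0$ implies $G\preceq x/2$. Below, $c'$ stands for various positive constants.

Suppose first that $\|h\|_o\le\eta_0(1-\alpha)$. Then $\beta(1-\alpha)\gtrsim\epsilon$ by \eqref{eq:eps}. Since $x-u\succeq0$,
\[
y-v=(x-u)+\tau^{-1}\big((1-\alpha)u-h\big)\succeq\tau^{-1}\big((1-\alpha)x-h\big)\succeq\frac{1-\alpha}{2\tau}\,x .
\]
Hence $\tau z-y\succeq\frac12\beta(1-\alpha)x\succeq c'\epsilon y$, and so $d_H(y,z)\le r-\log(1+c'\epsilon)$. This contradicts $\Delta\le\eta\epsilon$ if $\eta$ is small.

Therefore $\|h\|_o>\eta_0(1-\alpha)$. In particular $v\ne0$, and $\|h\|_o\gtrsim\epsilon/\beta$ by \eqref{eq:eps}. Apply Proposition \ref{prop:cone} to $u/u(o)$ and $v/v(o)$, which differ by $h/v(o)$. As $v(o)\lesssim1$ and $z\preceq x$, we get
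\[
u+v\succeq\alpha u+v\succeq c_0\frac{\|h\|_o^2}{v(o)}\,k_o\succeq c'\frac{\epsilon^2}{\beta^2}\,z .
\]
Consequently $m-z=\beta(au+(1-a)v)\succeq c'\epsilon^2\beta^{-1}z$. The number $\epsilon^2/\beta$ is bounded, because $\epsilon\le\min\{1,2r\}$. So $\log M(z/m)\le-2c_2\epsilon^2/\beta$ for some $c_2\in(0,1]$. Add this to \eqref{eq:upper} and require $\eta\le4c_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\lambda=8/\eta$ and $d=\lambda d_H$. By Lemmas \ref{lem:uc} and \ref{lem:geometric} it suffices to prove \eqref{eq:main} for midpoints of straight segments.

Assume first $0<d(x,y)\le1$ and use the notation of Lemma \ref{lem:local}. The right hand side of \eqref{eq:main} equals $\cosh(\lambda\bar r)\cosh(\lambda\Delta/2)$. We claim that
\[
\gamma:=\log\cosh(\lambda\bar r)+\log\cosh(\lambda\Delta/2)-\log\cosh d(z,m)\gtrsim\epsilon^2 .
\]
Let $\Delta\ge\eta\epsilon$. The function $\log\cosh$ is $1$-Lipschitz, and $\log\cosh a\ge a^2/4$ for $|a|\le1$. So part (1) of the lemma gives
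\[
\gamma\ge\frac{\lambda^2\Delta^2}{16}-\frac{\lambda\Delta^2}{4\eta}=\frac{2\Delta^2}{\eta^2}\ge2\epsilon^2 .
\]
Let $\Delta\le\eta\epsilon$. By part (2) the number $a=c_2\epsilon^2/(1-e^{-r})$ is at most $\bar r$, and
\[
\gamma\ge\int_{\bar r-a/2}^{\bar r}\lambda\tanh(\lambda\sigma)\,d\sigma\ge\frac{\lambda a}2\tanh\frac{\lambda\bar r}2\ge\frac{\lambda c_2}{2}\,\epsilon^2 .
\]
Here we used $\lambda\bar r/2\ge r$ and $\tanh r\ge1-e^{-r}$. This proves the claim. Since $\log\cosh(c\lambda\epsilon/2)\le c^2\lambda^2\epsilon^2/8$, there is $c\in(0,1]$ such that \eqref{eq:main} holds whenever $d(x,y)\le1$.

Now let $(x_\sigma)_{\sigma\in[-l,l]}$ be any straight segment, parametrized by arclength, and put $\phi(\sigma)=\cosh d(z,x_\sigma)$. Let $\psi$ be the solution of $\psi''=c^2\psi$ with the same boundary values as $\phi$. It is positive. At each interior point and for small $h>0$
\[
2\cosh(ch)\,\phi(\sigma)\le\phi(\sigma-h)+\phi(\sigma+h),
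\]
and $\psi$ satisfies this with equality. So the largest maximum point of $\phi/\psi$ is not interior, and $\phi\le\psi$. Since $2\cosh(cl)\,\psi(0)=\phi(-l)+\phi(l)$, this is \eqref{eq:main}.
\end{proof}

\section*{Shalom's conjecture}

Recall that a cocycle for a representation $\pi$ is a map $b$ with $b(gh)=b(g)+\pi(g)b(h)$. It defines the affine action $g\cdot v=\pi(g)v+b(g)$. We write $|g|$ for the word length.

\begin{thm}
Every word hyperbolic group $\Gamma$ has a representation $\pi$ on a Hilbert space and a cocycle $b$ for $\pi$ such that
\[
\sup_{g\in\Gamma}\|\pi(g)\|<\infty\qquad\text{and}\qquad\|b(g)\|^2\asymp|g| .
\]
In particular, $\Gamma$ has a proper, uniformly Lipschitz, affine action on a Hilbert space.
\end{thm}

\begin{proof}
We use case (B) and let $o$ be the identity of $\Gamma$. Let $H$ be the quotient of $(V,\|\cdot\|_o)$ by the constant functions, and let $\pi$ be induced by left translation $(gF)(x)=F(g^{-1}x)$. By \eqref{eq:base}
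\[
\|gF-F(g^{-1})\|_o=\|F-F(g^{-1})\|_{g^{-1}}\lesssim\|F\|_o .
\]
So $\pi$ is uniformly bounded.

Let $b(g)$ be the class of $\bar T_g-\bar T_o\in\F(\Gamma)$. It is a cocycle because $g\bar T_h=\bar T_{gh}$. Along a geodesic from $g$ to $o$ the function $\bar T_g-\bar T_o$ is a sum of $|g|$ elementary functions, each bounded by $2$. Thus Lemma \ref{lem:transport} gives $\|b(g)\|^2\lesssim|g|$. On the other hand, every representative $F$ of $b(g)$ satisfies
\[
2|g|\le2\bar T(o,g)=F(o)-F(g)\lesssim(1+|g|)^{1/2}\,\|F\|_o
\]
by \eqref{eq:B}. Hence $\|b(g)\|^2\gtrsim|g|$.
\end{proof}

\end{document}
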